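\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dv}{div}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
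\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Dt}{\tilde\Delta}

\title{Stable rationality of real conic bundles with quartic discriminant curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study stable and retract rationality of real conic bundles over $\PP^2$ with smooth quartic discriminant curve. Apart from one topological type, we prove that such a threefold is retract rational, and even a birational factor of a rational variety, exactly when it is universally $\CH_0$-trivial. Stably rational, irrational members occur in precisely four of the topological classes. Away from the exceptional type, the stably rational members are dense among the double covers of $\PP^1\times\PP^2$ with connected real locus. They are also dense among real intersections of two quadrics in $\PP^5$ with connected real locus. For a double cover of the exceptional type we prove that the symmetric square is stably rational. The same method shows that $x^2+y^2+z^2=u\,p(u)$ is stably rational over $\R$ for every positive quadratic polynomial $p$.
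\end{abstract}

\maketitle

\section{Introduction}

Once a variety is known to be irrational, one can ask how far it is from being rational. It may become rational after multiplication by a projective space, or it may at least be a retract of a rational variety. This paper treats these questions for a family of real threefolds that are all rational over $\C$. For real varieties, rationality and its variants are always meant over $\R$.

Let $X\to\PP^2$ be a geometrically standard real conic bundle whose discriminant curve $\Delta$ is a smooth quartic, and let $\Dt\to\Delta$ be its discriminant cover. Following Ji and Ji \cite{JJ}, we write $(**/*)$ for the class of those $X$ for which $\Dt(\R)$ has topological type $**$ and $\Delta(\R)$ has type $*$. Their main theorem locates rational and irrational members in these classes. When $X(\R)$ is nonempty and connected, irrationality is detected there by the intermediate Jacobian torsor obstruction of \cite{HT,BW}, which says nothing about stable rationality.

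We say that $X$ is of \textsf{disc type} if $\Delta(\R)$ is a single oval and the image of $X(\R)$ is the closed disc bounded by this oval. Our main result is the following.

\begin{thm}\label{thm:main}
Let $X\to\PP^2$ be a geometrically standard real conic bundle with smooth quartic discriminant curve.
\begin{enumerate}
\item\label{main:equiv} If $X$ is not of disc type, the following are equivalent: $X$ is universally $\CH_0$-trivial; $X$ is retract rational; $X\times U$ is rational for some real variety $U$.
\item\label{main:four} Each of the classes $(\emptyset/\emptyset)$, $(\emptyset/\text{1 oval})$, $(\emptyset/\text{2 non-nested ovals})$ and $(\emptyset/\text{2 nested ovals})$ contains members that are stably rational but not rational.
\item\label{main:other} In every other class, $X$ is rational as soon as $X(\R)$ is nonempty and connected. In particular, the stably rational members of these classes are rational.
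\end{enumerate}
\end{thm}

Part \eqref{main:other} was known when $\Dt(\R)\neq\emptyset$ \cite[Theorem 1.1(6)]{JJ}. It was also known \cite[Theorem 1.2]{JJ} for the double covers $Y\to\PP^1\times\PP^2$ given by
\begin{equation}\label{eq:Y}
z^2=Q_t(u,v,w),\qquad Q_t=t^2Q_1+2tQ_2+Q_3,
\end{equation}
where the $Q_i$ are quadratic forms. These models were introduced by Frei, Ji, Sankar, Viray and Vogt \cite{FJSVV}. The same authors later showed that, unless $\Delta(\R)$ is a single oval, $Y$ is rational exactly when the quadric surface bundle $\pi_1\colon Y\to\PP^1$ has a section \cite{FJSVV2}. For stable rationality the behavior is quite different.

\begin{thm}\label{thm:dense}
In each of the following families, the stably rational members are dense for the Euclidean topology on the coefficients:
\begin{enumerate}
\item the real double covers \eqref{eq:Y}, with $\Delta$ smooth, that have nonempty connected real locus and are not of disc type;
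\item the smooth real intersections of two quadrics in $\PP^5$ with nonempty connected real locus.
\end{enumerate}
The members with no section of $\pi_1$, respectively with no real line, form a nonempty open set of irrational threefolds. So the stably rational, irrational threefolds are dense in these open sets.
\end{thm}

The closest earlier result is due to Tschinkel and Zhang. They gave a stably rational, irrational intersection of two quadrics over $\Q$ and over $\R$, by fibering it in quartic del Pezzo surfaces with a special Galois action \cite[Example 5.2]{TZ}. Our construction needs no such fibration. It applies whenever the associated genus two curve has a suitable map of odd degree to an elliptic curve (Theorem~\ref{thm:odd}). Density comes from allowing this degree to be arbitrary.

The equivalence in Theorem~\ref{thm:main} is a case of a statement over other fields.

\begin{thm}\label{thm:field}
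Let $k$ be a field of characteristic zero. Let $X$ be either a smooth intersection of two quadrics in $\PP^5_k$, or a double cover \eqref{eq:Y} with $\Delta$ smooth such that some fiber of $\pi_1$ over a $k$-point is isomorphic to $\PP^1_k\times\PP^1_k$. The following are equivalent: $X$ is universally $\CH_0$-trivial; $X$ is retract rational; $X\times U$ is rational for some $k$-variety $U$.
\end{thm}

The double covers of disc type are birational to threefolds
\[X_f\colon\quad x^2+y^2+z^2=f(u)\]
with $f$ of degree five. Colliot-Th\'el\`ene and Pirutka \cite{CTP} proved universal $\CH_0$-triviality for many $X_f$. They asked whether these are stably or retract rational, already for $f=u(u^2+1)$.

\begin{thm}\label{thm:disc}
Let $f\in\R[u]$ be separable of degree $2g+1\geq3$, with exactly one real root. Then $\Sym^gX_f$ is stably rational. In particular, $X_f$ is stably rational if $\deg f=3$, and $\Sym^2Y$ is stably rational for every double cover $Y$ of disc type.
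\end{thm}

Already for cubic $f$, this fails over some non-archimedean real closed fields, by a theorem of Benoist and Pirutka \cite{BP}. In our proof the archimedean property enters through the Stone--Weierstrass theorem.

The proofs rest on one auxiliary variety. A quadric surface bundle over $\PP^1$ determines a curve $\Gamma$ and a quaternion algebra on it, and Colliot-Th\'el\`ene and Skorobogatov \cite{CTSk} described its zero-cycles by reduced norms. We consider the solutions of $\Nrd\xi=\lambda\Nrd\eta$ in sections of large degree on $\Gamma$. For fixed $\eta$ the equation reduces to linear algebra. For fixed $\lambda$ it does so too, provided that $\lambda$ is a norm. Comparing two projections in this way is the pattern of the torsor method of \cite{BCSS}, and our use of Hecke modifications is in the spirit of \cite{KS}. We also use Cassels' argument for small zeros of quadratic forms \cite{Cassels,Prestel} and an observation on cubics from \cite{GS}.

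We do not determine here exactly which members are universally $\CH_0$-trivial, and we were unable to settle the following.

\begin{question}
Is every double cover of disc type stably rational? Some are, by Example~\ref{ex:disc}.
\end{question}

\begin{question}
Can $U$ always be taken to be a projective space in Theorem~\ref{thm:main}\eqref{main:equiv}?
\end{question}

\subsection{Outline}
Section~\ref{sec:prelim} recalls the relation between quadric bundles and norms, and sorts the real conic bundles by birational model. Section~\ref{sec:norm} studies the norm equation and proves Theorem~\ref{thm:field}. In Section~\ref{sec:real} we work over $\R$ and prove Theorems~\ref{thm:dense} and~\ref{thm:disc}. Section~\ref{sec:examples} gives explicit examples and completes the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

All fields have characteristic zero. Tensor products with line bundles are written by juxtaposition.

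A variety is \textsf{retract rational} if the identity of some dense open subset factors through an open subset of a projective space. A smooth projective $k$-variety $X$ is \textsf{universally $\CH_0$-trivial} if $\deg\colon\CH_0(X_K)\to\Z$ is bijective for every field $K\supset k$; this is a birational invariant. If $X\times U$ is rational, then $X$ is retract rational. Retract rationality implies universal $\CH_0$-triviality, which over $\R$ implies that $X(\R)$ is nonempty and connected. See \cite[\S1.1]{CTP}.

\subsection{Quadric surface bundles and norms}\label{sec:bundles}
Let $\Gamma$ be a smooth projective geometrically connected curve of genus $g$ over $k$, with canonical bundle $\omega$. Let $\cA$ be an Azumaya algebra of rank $4$ on $\Gamma$, with class $\alpha\in\Br\Gamma$ and associated smooth conic bundle $\cC\to\Gamma$.

Over $\bar k$ we have $\cA=\mathcal End(\cV)$ for a bundle $\cV$ of rank two. The points of $\cC$ are then the lines in the fibers of $\cV$, and $\Nrd$ is the determinant. An element of rank one in a fiber of $\cA$ gives a point of $\cC$, namely its image. If $\alpha\neq0$ then $\cV$ is semistable: a destabilizing line subbundle is unique, so it would give a section of $\cC$ over $k$.

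Let $K\supset k$ be a field, and let $\lambda$ be a nonzero rational section of the square of a line bundle on $\Gamma_K$. It has a class in $K(\Gamma)^*$ modulo squares. We call $\lambda$ a \textsf{norm} if this class is a reduced norm from $\cA\otimes K(\Gamma)$. In that case the quadratic form $\Nrd\xi-\lambda\Nrd\eta$ is hyperbolic over $K(\Gamma)$. By a theorem of Merkurjev and Suslin,
\[\lambda\text{ is a norm}\iff(\lambda)\cup\alpha=0\text{ in }H^3(K(\Gamma),\Z/2);\]
see \cite[Proposition 2.1]{CTP}. We call $\lambda$ a \textsf{local norm} if $\alpha$ vanishes at each closed point of $\Gamma_K$ where $\lambda$ has odd order. Then $(\lambda)\cup\alpha$ is unramified on $\Gamma_K$. Let $G(K)\subset K^*$ be the group of constants that are norms.

Let $M$ be a line bundle on $\Gamma$ such that $M^2$ is globally generated. Let $B\subset H^0(M^2)$ be the open cone of nonzero sections with reduced divisor. Let $\Sigma_M\to\PP(B)$ be the variety of pairs $(D,m)$, where $D\in\PP(B)$ and $m$ is a section of $\cC$ over $D$. Its fibers are Weil restrictions of conics. Over $K=k(\Sigma_M)$, every equation of the generic divisor $D$ is a local norm. We will consider the following condition:
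\begin{equation}\tag{$*$}\label{star}
\text{over $K=k(\Sigma_M)$, some equation of the generic divisor is a norm.}
\end{equation}

By a \textsf{quadric bundle of genus $g\geq1$} we mean a quadric surface bundle $\pi\colon X\to\PP^1$ whose determinant has exactly $2g+2$ geometric zeros, all simple. Its total space is smooth. Its discriminant is a double cover $\rho\colon\Gamma\to\PP^1$ of genus $g$, and its even Clifford algebra gives a class $\alpha\in\Br\Gamma$ as above. The generic fiber of $\pi$ is the Weil restriction of the generic fiber of $\cC$; see \cite[Th\'eor\`eme 2.5]{CTSk} and \cite[\S2.2]{CTP}. Hence $\pi$ has a section if and only if $\alpha=0$, and in that case $X$ is rational. Every divisor in $|\rho^*\cO(g)|$ is a sum of $g$ fibers of $\rho$. Therefore
\begin{equation}\label{eq:sym}
\Sigma_M\text{ is birational to }\Sym^gX\quad\text{if }M^2\cong\rho^*\cO(g).
\end{equation}
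For $g=2$ we may take $M=\omega=\rho^*\cO(1)$. The next lemma is the elementary direction of the description of zero-cycles in \cite{CTSk}.

\begin{lem}\label{lem:ch0}
If a quadric bundle $X$ of genus two is universally $\CH_0$-trivial, then \eqref{star} holds for $M=\omega$.
\end{lem}

\begin{proof}
Let $K=k(\Sym^2X)$ and let $z$ be the generic zero-cycle of degree two. Let $z_0$ be a zero-cycle of degree two in a fiber over a point $t_0\in\PP^1(k)$. Write $z-z_0=\sum\dv\varphi_i$, with functions $\varphi_i$ on integral curves $C_i\subset X_K$. Then $\pi_*z-2t_0$ is the divisor of
\[h=\prod\Nm_{K(C_i)/K(t)}\varphi_i,\]
where the product is over the horizontal $C_i$. The generic quadric has a point over $K(C_i)$, so $K(C_i)\otimes_{K(t)}K(\Gamma)$ splits $\alpha$. Norms from a splitting algebra are reduced norms, so $h$ is a norm. Multiplying $h$ by the square of an equation of $t_0$ gives the required section.
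\end{proof}

\subsection{Double covers and intersections of two quadrics}
Assume that $\Delta=(Q_1Q_3-Q_2^2=0)$ is smooth. For $Y$ as in \eqref{eq:Y}, the first projection $\pi_1$ is a quadric bundle of genus two, with $\Gamma\colon y^2=-\det Q_t$. The second projection $\pi_2$ is a geometrically standard conic bundle with discriminant curve $\Delta$, and $\Dt$ is obtained by adjoining $\sqrt{Q_1}$. Over $\R$, every discriminant cover of a smooth quartic arises in this way. The generic fibers of two conic bundles with the same cover differ by an element of $\Br\R=\Z/2$. For these facts see \cite[Theorem 2.1 and Proposition 2.2]{JJ}.

\begin{defn}
A threefold is \textsf{admissible} if it is a smooth intersection of two quadrics in $\PP^5$ with a rational point, or a double cover \eqref{eq:Y} for which some fiber of $\pi_1$ over a rational point is isomorphic to $\PP^1\times\PP^1$.
\end{defn}

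\begin{lem}\label{lem:admissible}
An admissible threefold $X$ is birational to a quadric bundle of genus two, and is stably birational to the corresponding variety $\Sigma_\omega$.
\end{lem}

\begin{proof}
We first show that $X$ is birational both to a quadric bundle of genus two and to a geometrically integral cubic hypersurface.

An intersection of two quadrics through $[1:0:\dots:0]$ has equations $x_0l_1+q_1=x_0l_2+q_2=0$. It is birational to the cubic $l_1q_2=l_2q_1$, and to the bundle
\[t_0l_1+t_1l_2=t_0q_1+t_1q_2=0\quad\text{in }\PP^1\times\PP^4.\]
Each member of the original pencil is the orthogonal sum of a hyperbolic plane and the corresponding fiber of this bundle. So the bundle has genus two.

For a double cover, move the split fiber to $t=\infty$. By Witt cancellation we may take $Q_1=u^2+vw$. Setting $v=1$ and $z=tu+z'$ turns \eqref{eq:Y} into the cubic
\[z'^2+2tuz'=t^2w+2tQ_2(u,1,w)+Q_3(u,1,w).\]

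Now let $W$ be a geometrically integral cubic. As in \cite{GS}, the pairs consisting of a point of $W$ and a line through it form a projective bundle over $W$. Taking the residual intersection maps this bundle birationally onto $\Sym^2W$. So $X$ is stably birational to $\Sym^2X$, and we conclude by \eqref{eq:sym}.
\end{proof}

\subsection{Real models}\label{sec:models}
By Witt's theorem \cite{Witt}, evaluation at real points identifies the Brauer group of a smooth projective real curve with the group of locally constant functions from its real locus to $\Z/2$. All these classes are quaternion classes, since they split over $\C$.

For a real quadric bundle $X$, let $S\subset\Gamma(\R)$ be the set where $\alpha\neq0$. It is the preimage of the closure of the set of $t$ whose fiber is definite. If $X(\R)$ is nonempty and connected and $\alpha\neq0$, then the definite fibers fill a single interval, so $S$ is a single circle.

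If $X$ is admissible, then $S\neq\Gamma(\R)$, because some fiber has signature $(2,2)$. For an intersection of two quadrics, such a fiber exists because the signature is reversed in passing from $(t_0,t_1)$ to $(-t_0,-t_1)$.

For a real double cover $Y$, let $\nu(t)$ be the number of positive eigenvalues of $Q_t$. It changes by $\pm1$ at each real branch point of $\Gamma$. A smooth fiber of $\pi_1$ is definite when $\nu=0$ and is split when $\nu=2$.

Suppose that $\nu$ takes the value $0$, and choose the coordinate $t$ so that $Q_1$ is negative definite. Then $\Dt(\R)=\emptyset$, and the image of $Y(\R)$ in $\PP^2(\R)$ is the region $Q_1Q_3-Q_2^2\leq0$ \cite[Proposition 2.2 and Lemma 2.8]{JJ}. The other conic bundle with this discriminant cover comes from an intersection of two quadrics; compare \cite[\S3]{FJSVV2}. Explicitly, let $B_1$ be the symmetric bilinear form with $B_1(x,x)=Q_1(x)$, and let $Z_Q\subset\PP^5$ be the base locus of the pencil
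\begin{equation}\label{eq:pencil}
q_t(x,y)=Q_3(x)-Q_1(y)+2t\bigl(B_1(x,y)+Q_2(x)\bigr)=Q_t(x)-Q_1(y-tx).
\end{equation}
Its determinant is $-\det Q_1\det Q_t$. So $Z_Q$ is smooth and has the same curve $\Gamma$ as $Y$. The form $q_t$ has signature $(3+\nu(t),3-\nu(t))$.

Blow up the conic $x=Q_1(y)=0$ and project to $x$. The result is a geometrically standard conic bundle with discriminant curve $\Delta$. Where $Q_1(x)\neq0$, its fiber is
\[Q_1(y')=(Q_1Q_3-Q_2^2)(x)/Q_1(x),\qquad B_1(x,y')=0.\]
The binary form on the left has discriminant $Q_1(x)$, so the discriminant cover is $\Dt$. The real image is $Q_1Q_3-Q_2^2\geq0$, so the generic fiber differs from that of $Y$.

\begin{prop}\label{prop:models}
Let $X$ be as in Theorem~\ref{thm:main}, with $X(\R)$ nonempty and connected.
\begin{enumerate}
\item\label{mod:a} If $X$ is not of disc type, then it is rational or birational to an admissible threefold. If moreover $X$ is a double cover and $\pi_1$ has no section, then $X$ itself is admissible.
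\item\label{mod:b} If $\Delta(\R)$ has three or four ovals, then $X$ is rational.
\item\label{mod:c} If $X$ is a double cover of disc type, then it is birational to $X_f$ for a separable quintic $f$ with exactly one real root.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Y$ be the double cover with the same discriminant cover as $X$.

Suppose first that $Y$ is of disc type. Its real image lies on one side of the oval, so the fibers over the oval are pairs of conjugate lines. Hence $Y(\R)$ is obtained from the product of a disc and a circle by collapsing the circles over the boundary. It is a $3$-sphere, so $\pi_1$ has no section and $\nu$ takes the value $0$. If $\nu(t)\geq2$, then $Q_t$ would be positive on a line, and this line would lie in the disc, which is impossible. So $\nu$ takes exactly the values $0$ and $1$. By connectedness there are two real branch points, and $\alpha=(-1,-1)$. Move one branch point to infinity and write $\Gamma\colon y^2=-f(t)$. Then $Y$ and $X_f$ have the same $\Gamma\to\PP^1$ and the same $\alpha$. This proves \eqref{mod:c}.

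Conversely, suppose that $Y(\R)$ is nonempty and connected and that $\nu$ takes the value $0$ but not the value $2$. Then $\pi_1$ is a Morse function on $Y(\R)$ with two critical points, so $Y(\R)$ is a sphere. Its image under $\pi_2$ is a compact surface with boundary $\Delta(\R)$. Since the fibers are connected, $H^1(-,\Z/2)$ of this surface injects into that of $Y(\R)$. So the surface is a disc, and $Y$ is of disc type.

If $X$ and $Y$ have the same generic fiber, \eqref{mod:a} follows from the preceding paragraph, and \eqref{mod:b} is \cite[Theorem 1.2]{JJ}. So assume that the generic fibers differ.

Suppose that $\pi_1$ has a section. Then $Y(\R)$ is nonempty and connected. By \cite[Theorem 1.2]{FJSVV2}, two conic bundles with the same cover and nonempty connected real loci have the same generic fiber unless $\Delta(\R)$ is a single oval. So $\Delta(\R)$ is one oval, and $X(\R)$ and $Y(\R)$ lie over its two sides. As $Y$ is not of disc type, $X$ is. This case therefore does not arise in \eqref{mod:a} or \eqref{mod:b}.

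If $\pi_1$ has no section, then $X$ is birational to $Z_Q$, which proves \eqref{mod:a}. In the situation of \eqref{mod:b}, there are then three ovals and $Y(\R)$ has three components, by \cite[Proposition 3.1 and Corollary 2.10]{JJ}. So $\nu$ alternates between $0$ and $1$. The quadric bundle attached to $Z_Q$ has signatures $(2+\nu,2-\nu)$, none of which is definite. Its class $\alpha$ is zero, so $X$ is rational.
\end{proof}

\section{The norm equation}\label{sec:norm}

Fix $\Gamma$, $\cA$ and $M$ as in Section~\ref{sec:bundles}. For a line bundle $N$ on $\Gamma$ of large degree $n$, put
\[T=\{(\lambda,\xi,\eta)\in B\times H^0(\cA MN)\times H^0(\cA N):\ \Nrd\xi=\lambda\Nrd\eta\}.\]
We study the projections of $T$ to $\lambda$ and to $\eta$ in turn.

\subsection{The projection to $\lambda$}
We need $n$ to be independent of $\lambda$ and of its field of definition. The following version of Cassels' bound provides this.

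\begin{lem}\label{lem:cassels}
Fix integers $r\geq1$ and $d$, and a line bundle $L$ on $\Gamma$. There is a constant $C$ with the following property. Let $K\supset k$ be any field. Let $\cF$ be a bundle on $\Gamma_K$ of rank $2r$ and degree at least $d$, with an $L$-valued quadratic form $q$ that is hyperbolic at the generic point. Then $\cF$ has a totally isotropic subbundle of rank $r$ that is an iterated extension of line bundles of degree at least $-C$.
\end{lem}

\begin{proof}
Twisting by powers of a fixed ample bundle and applying Riemann--Roch, we find a constant $C_1$, depending only on $\Gamma$, such that every bundle of slope $\mu$ on $\Gamma_K$ has a line subbundle of degree at least $\mu-C_1$.

Let $\cI\subset\cF$ be an isotropic line subbundle of maximal degree $-h$. Choose a subbundle $\cW\supset\cI$ of rank two with
\[j:=\deg\cW/\cI\geq(d+h)/(2r-1)-C_1.\]
Suppose that $h$ is so large that $2j>\deg L$ and $j+h>2C_1$. There are three cases.
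\begin{itemize}
\item If $q|_\cW=0$, then $\cW$ has an isotropic line subbundle of degree at least $(j-h)/2-C_1>-h$.
\item If $q|_\cW$ has generic rank one, then it induces a nonzero map $(\cW/\cI)^2\to L$. This contradicts $2j>\deg L$.
\item Otherwise $\cW$ has a second isotropic line subbundle $\cI'$, and $q$ induces a nonzero map $(\cW/\cI)(\cW/\cI')\to L$. Hence $\deg\cI'\geq2j-\deg L-h>-h$.
\end{itemize}
Each case is impossible, so $h$ is bounded.

The line bundle $\cF/\cI^\perp$ injects into $\cI^{-1}L$. Hence $\cI^\perp/\cI$ has degree at least $d-\deg L$. It is again generically hyperbolic, and we conclude by induction on $r$.
\end{proof}

\begin{lem}\label{lem:corank}
Fix a line bundle $L$ of degree $l\geq0$ and an integer $e\geq0$. If $n$ is large in terms of $g$, $l$ and $e$, then the following holds over every algebraically closed field containing $k$.

Let $\cL$ and $\cQ$ be bundles of rank $4$ such that $H^1(\cL N')=H^1(\cQ N')=0$ for all line bundles $N'$ of degree at least $e$. Let $b\colon\cL\otimes\cQ\to L$ be a pairing such that $\cL\to\cQ^\vee L$ is injective, with cokernel of length at most $2$ at each point. For $v\in H^0(\cQ N)$ put
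\[b_v=b(-,v)\colon H^0(\cL N)\to H^0(LN^2).\]
Then for each $j\geq1$, the locus of $v$ where the cokernel of $b_v$ has dimension $j$ has codimension greater than $j$.
\end{lem}

\begin{proof}
It suffices to show that the pairs $(v,\varphi)$, with $\varphi$ a nonzero linear form on $H^0(LN^2)$ and $\varphi\circ b_v=0$, form a set of dimension less than $h^0(\cQ N)$.

Given $\varphi\neq0$, choose an effective divisor $D$ of least degree $r$ such that $\varphi$ vanishes on $H^0(LN^2(-D))$. Then $r\geq1$. Also $r\leq n+l+1$. Indeed, a line bundle $A$ of degree $n+\lfloor l/2\rfloor+1$ has more sections than $LN^2A^{-1}$, so some nonzero $a\in H^0(A)$ satisfies $\varphi(a\cdot H^0(LN^2A^{-1}))=0$.

For large $n$, it follows that $\varphi$ factors through $H^0(LN^2|_D)$. Let $s\leq r$ be the number of points of the support of $D$ at which $b$ is not perfect. The forms $\varphi$ with given $r$ and $s$ lie in a family of dimension at most $(r-s)+r=2r-s$.

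By minimality of $r$, the form $\varphi$ vanishes on no nonzero submodule of $LN^2|_D$. It therefore identifies $\Hom(\cQ N|_D,LN^2|_D)$ with the linear dual of $\cQ N|_D$. So the bilinear form $\varphi\circ b$ on $\cL N|_D\times\cQ N|_D$ has rank at least $4r-2s$.

If $r\leq n-e$, the restriction maps from $H^0(\cL N)$ and $H^0(\cQ N)$ to $D$ are surjective. In general their cokernels have dimension at most $4(l+1+e)$. So on global sections, $\varphi\circ b$ has rank at least $4r-2s$ if $r\leq n-e$, and at least $4r-2s-8(l+1+e)$ otherwise. Since $2r-s\geq r$, this rank exceeds $2r-s$ in both cases once $n\geq e+8(l+1+e)$.

The $v$ with $\varphi\circ b_v=0$ form a subspace whose codimension is this rank. The dimension bound follows.
\end{proof}

\begin{prop}\label{prop:first}
If $n$ is large, then for every field $K\supset k$ and every $\lambda\in B(K)$ that is a norm, the fiber $T_\lambda$ is geometrically integral and $K$-rational. Moreover, $T$ is geometrically integral.
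\end{prop}

\begin{proof}
Put $L=M^2$. On $\cF=\cA M\oplus\cA$ consider the $L$-valued form $q=\Nrd\xi-\lambda\Nrd\eta$. Let $\cL$ be the subbundle given by Lemma~\ref{lem:cassels}, and put $\cQ=\cF/\cL$. The vanishing hypothesis of Lemma~\ref{lem:corank} holds with $e$ independent of $K$ and $\lambda$. For $\cL$ this follows from its filtration, and for $\cQ$ from its being a quotient of the fixed bundle $\cF$.

The polar form of $q$ induces a pairing $b\colon\cL\otimes\cQ\to L$. The square of its determinant is, up to sign, the determinant of the polar form, which has divisor $4\dv\lambda$. Since $\dv\lambda$ is reduced, Lemma~\ref{lem:corank} applies.

Choose a $K$-linear splitting $\sigma$ of $H^0(\cF N)\to H^0(\cQ N)$. In coordinates $(v,v')\in H^0(\cQ N)\times H^0(\cL N)$, the scheme $T_\lambda$ is given by
\[q(\sigma v)+b_v(v')=0.\]
Each of its components has dimension at least $\delta=h^0(\cF N)-h^0(LN^2)$. Over the dense open set where $b_v$ is surjective, $T_\lambda$ is a bundle of affine spaces, of total dimension $\delta$. By Lemma~\ref{lem:corank}, the rest has smaller dimension. So $T_\lambda$ is a geometrically irreducible, generically smooth complete intersection. It is therefore geometrically integral, and it is $K$-rational.

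By Tsen's theorem, every geometric point of $B$ is a norm. So all geometric fibers of $T\to B$ are integral of dimension $\delta$. Every component of $T$ has dimension at least $\dim B+\delta$. Hence $T$ is also a geometrically irreducible, generically smooth complete intersection.
\end{proof}

\subsection{The projection to $\eta$}

\begin{lem}\label{lem:det}
Let $\cV_1$ and $\cV_2$ be bundles of rank two on $\Gamma_{\bar k}$ with $\det\cV_1\cong\det\cV_2$. For large $n$, the map $\det\colon\Hom(\cV_1,\cV_2N)\to H^0(N^2)$ is dominant.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:corank} to $\cL=\cQ=\mathcal Hom(\cV_1,\cV_2)$ and the polar form of the determinant. The differential of $\det$ at $v$ is $b_v$, which is surjective for general $v$.
\end{proof}

\begin{prop}\label{prop:second}
For large $n$, the variety $T$ is rational in each of the following cases:
\begin{enumerate}
\item[(a)] $g=2$, $\alpha\neq0$ and $M=\omega$;
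\item[(b)] $\rho\colon\Gamma\to\PP^1$ is a double cover, $g\geq1$, $\cA$ is a constant algebra, and $M^2\cong\rho^*\cO(g)$;
\item[(c)] $g=1$, $\cV$ is stable of odd degree, and $M=\cO$.
\end{enumerate}
In cases \textup{(a)} and \textup{(b)}, the variety $\tilde T=T\times_{\PP(B)}\Sigma_M$ is rational as well.
\end{prop}

\begin{proof}
Let $\cP$ be the variety of pairs $(\eta,\ell)$, where $\eta\in H^0(\cA N)$ is such that $\Nrd\eta$ has a reduced divisor $D_\eta$, and $\ell$ is a section of $\cC$ over $D_\eta$. It is nonempty by Lemma~\ref{lem:det}. The image of $\eta$ gives one such section. So the generic fiber of $\cP$ over the space of $\eta$ is a Weil restriction of $\PP^1$, and $\cP$ is rational.

Let $T^\circ\subset T$ be the open set where $D_\eta$ is reduced and disjoint from $\dv\lambda$. On $T^\circ$, the section $\xi$ has rank one along $D_\eta$. Taking its image defines a morphism $T^\circ\to\cP$.

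Let $\cH_\ell\subset\cA MN$ be the subsheaf of sections whose image at each point of $D_\eta$ lies in $\ell$. For $\xi\in H^0(\cH_\ell)$, the section $\Nrd\xi$ is divisible by $\Nrd\eta$, and the quotient is $\lambda$. So the fiber of $T^\circ$ over $(\eta,\ell)$ is an open subset of the vector space $H^0(\cH_\ell)$. It therefore suffices to show that $T^\circ\to\cP$ is dominant, and we may do this over $\bar k$.

In case (c) we have $\cH_\ell=\mathcal Hom(\cV,\cV_\ell)$, where $\cV_\ell\subset\cV N$ has determinant isomorphic to $\det\cV$. If $\ell$ is the image of $\eta$, then $\cV_\ell\cong\cV$. Hence $\cV_\ell$ is stable for general $(\eta,\ell)$. By Atiyah \cite{Atiyah}, a stable bundle of rank two and odd degree on $\Gamma$ is determined by its determinant. An isomorphism $\cV\to\cV_\ell$ gives a point of $T^\circ$ over $(\eta,\ell)$.

In cases (a) and (b) we use the following claim.

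\smallskip\noindent\emph{Claim. There are $D\in\PP(B)$ and lines $m_x\subset\cV_x$, for $x\in D$, such that no nonzero $\varphi\colon\cV\to\cV\omega$ kills all the $m_x$.}\smallskip

In case (b), $\cV$ is trivial and $\varphi$ is a matrix of binary forms of degree $g-1$. The divisor $D$ consists of $g$ fibers of $\rho$. Choose different lines at the two points of each fiber. Then $\varphi$ vanishes at $g$ points of $\PP^1$, so it is zero.

In case (a), $\cV$ is semistable, of slope $\mu$ say, and the pairs $(D,m)$ form a variety of dimension $6$. Suppose that $\varphi$ kills the $m_x$ and $\det\varphi\neq0$. Then $D=\dv\det\varphi$ and $m_x=\ker\varphi(x)$. The space $\Hom(\cV,\cV\omega)$ has dimension $4+\dim\End\cV$. The automorphisms of $\cV$ act freely on such $\varphi$ by composition on the left, and preserve $(D,m)$. So the pairs obtained in this way form a set of dimension at most $4$.

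Suppose instead that $\varphi$ has generic rank one, with kernel $\cK$ of degree $\mu-s$, where $s\geq0$. The saturation of its image has degree at most $\mu+2$. So $s\leq2$, and $\varphi$ vanishes at no more than $2-s$ points. Hence $m_x=\cK_x$ for at least $2+s$ points of $D$. These subbundles move in a family of dimension at most $\max h^0(\cK^{-1}\otimes\cV/\cK)$. This line bundle has degree $2s\leq4$, so the dimension is at most $s+1$, by Clifford's theorem and Riemann--Roch. For fixed $D$, the resulting $m$ form a set of dimension at most $(s+1)+(2-s)=3<4$. This proves the claim.

Let $\cV'\supset\cV$ be the bundle of sections with at most simple poles along $D$, in the directions $m_x$. Then $\det\cV'\cong M^2\det\cV$. The claim says that $\Hom(\cV',\cV\omega)=0$. By Serre duality, $H^1(\mathcal Hom(\cV,\cV'))=0$.

By Lemma~\ref{lem:det} there are maps $\psi\colon\cV'\to\cV MN$ and $\eta\colon\cV\to\cV N$ with the same determinant, whose divisor is reduced and disjoint from $D$. Let $\xi=\psi|_\cV$, and let $\lambda$ be the determinant of $\cV\to\cV'$. Then $(\lambda,\xi,\eta)\in T^\circ$. At its image $(\eta,\ell)$, composition with $\psi$ gives $\mathcal Hom(\cV,\cV')\cong\cH_\ell$. So $H^1(\cH_\ell)=0$. The spaces $H^0(\cH_\ell)$ therefore form a vector bundle near this point of $\cP$, and $T^\circ\to\cP$ is dominant.

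Finally, on $T^\circ$ the section $\xi$ also has rank one along $\dv\lambda$. So the generic fiber of $\tilde T\to T$ is a Weil restriction of $\PP^1$, and $\tilde T$ is rational.
\end{proof}

\subsection{Comparing the two projections}
A point of $\Sigma_M$ determines $\lambda$ only up to a constant. The following notion accounts for this constant.

\begin{defn}
A \textsf{norm parametrization} for $(\Gamma,\alpha)$ is an integral $k$-variety $U$ with a dominant morphism $c\colon U\to\Gm$ satisfying two conditions. First, $c\in G(k(U))$. Second, for every $K\supset k$ and every $a\in G(K)$, the fiber $U_a$ is geometrically integral and $K$-rational.
\end{defn}

Norm parametrizations exist: take the variety $T$ for $M=\cO$, with $c=\lambda$. The second condition is Proposition~\ref{prop:first}. The first holds because $\Nrd\eta$ is not identically zero on $T$, as the points $(1,\eta,\eta)$ show.

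\begin{thm}\label{thm:key}
Assume that we are in case \textup{(a)} or \textup{(b)} of Proposition~\ref{prop:second}, and that \eqref{star} holds. Then $\Sigma_M\times U$ is stably rational for every norm parametrization $U$.
\end{thm}

\begin{proof}
Let $K=k(\Sigma_M)$, and let $\lambda_0$ be an equation of the generic divisor that is a norm. The generic fiber of $\tilde T\to\Sigma_M$ is the $K$-variety
\[\Omega=\{(a,\xi,\eta):\ a\in\Gm,\ \Nrd\xi=a\lambda_0\Nrd\eta\}.\]
At its generic point we have $\Nrd\eta\neq0$. So $a\lambda_0$ is a norm, and hence $a\in G(K(\Omega))$.

The maps $a\colon\Omega\to\Gm$ and $c\colon U_K\to\Gm$ are dominant, with geometrically integral generic fibers. Let $F$ be the function field of the product of these generic fibers. By the definition of $U$, the field $F$ is purely transcendental over $K(\Omega)=k(\tilde T)$. Since $c\lambda_0$ is a norm over $K(U)$, Proposition~\ref{prop:first} shows that $F$ is also purely transcendental over $K(U)=k(\Sigma_M\times U)$. As $\tilde T$ is rational, the theorem follows.
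\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
It suffices to assume that $X$ is universally $\CH_0$-trivial and to find $U$. An intersection of two quadrics with a zero-cycle of degree one has a rational point, by the theorems of Springer and Amer--Brumer \cite[\S\S17--18]{EKM}. So $X$ is admissible in both cases. If $\alpha=0$, then $X$ is rational. Otherwise Lemmas~\ref{lem:ch0} and~\ref{lem:admissible} and Theorem~\ref{thm:key} show that $X\times U$ is stably rational for any norm parametrization $U$. Replace $U$ by its product with a projective space.
\end{proof}

\section{Stable rationality over the real numbers}\label{sec:real}

To deduce stable rationality from Theorem~\ref{thm:key}, we must verify \eqref{star} and find a rational norm parametrization. We do this by reducing to a curve of genus one, or to a point.

\subsection{Two lemmas on local norms}

\begin{lem}\label{lem:elliptic}
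Let $E$ be a curve of genus one over $k$. Let $\alpha_1\in\Br E$ be a nonzero quaternion class that vanishes at some rational point. Then $(E,\alpha_1)$ has a rational norm parametrization. Moreover, for every $K\supset k$, each local norm in $K(E)^*$ is a constant multiple of a norm.
\end{lem}

\begin{proof}
The conic bundle $\cC\to E$ has a rational point, and an elementary transformation there changes the parity of $\deg\cV$. So we may choose $\cA$ with $\deg\cV$ odd. Then $\cV$ is stable, and Proposition~\ref{prop:second}(c) gives the first assertion.

Let $\lambda$ be a local norm. We may assume that $\alpha_1$ is nonzero over $K$, since otherwise every function is a norm. At each closed point $y$, the completion of $\cA\otimes K(E)$ contains an element $h_y$ whose reduced norm has the same valuation as $\lambda$. Indeed, if this valuation is odd, then the completed algebra is split. Take $h_y=1$ for almost all $y$.

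The lattices $\cA h_y$ define a left $\cA$-module $\cM\subset\cA\otimes K(E)$. Geometrically $\cM=\mathcal Hom(\cV',\cV)$, where $\det\cV'=\lambda^{-1}\det\cV\cong\det\cV$. The right order of $\cM$ is an Azumaya algebra of class $\alpha_1$, and geometrically it is $\mathcal End(\cV')$. So $\cV'$ is stable, and $\cV'\cong\cV$ by \cite{Atiyah}. Hence $H^0(\cM)$ is one-dimensional, and a nonzero section $h$ generates $\cM$. Then $\dv\Nrd h=\dv\lambda$.
\end{proof}

Let $F$ be a field and let $a\in H^3(F(\Gamma),\Z/2)$ be unramified on $\Gamma_F$. For a divisor $D=\sum n_xx$ on $\Gamma_F$, put
\[\langle a,D\rangle=\sum n_x\operatorname{cores}_{F(x)/F}a(x)\in H^3(F,\Z/2).\]
This vanishes if $D=\dv h$, by the reciprocity law \cite[\S2]{Rost} applied to $(h)\cup a$. For a divisor $\mathfrak c$ on $\Gamma\times\Gamma$, we write $\mathfrak c_y$ for its fiber over a point $y$ of the second factor, and $\mathfrak c_{\rm gen}$ for its generic fiber.

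\begin{lem}\label{lem:move}
Let $k=\R$, and assume that the set $S\subset\Gamma(\R)$ where $\alpha\neq0$ is a single circle. Let $\mathfrak c$ be a divisor on $\Gamma\times\Gamma$ such that $\mathfrak c_y$ has even degree on $S$ for all but finitely many $y\in\Gamma(\R)$. Then for every field $K\supset\R$ and every local norm $\lambda\in K(\Gamma)^*$,
\[\langle(\lambda)\cup\alpha,\mathfrak c_{\rm gen}\rangle=0\quad\text{in }H^3(K(\Gamma),\Z/2).\]
\end{lem}

\begin{proof}
Let $S'$ be a component of $\Gamma(\R)$. On the torus $S\times S'$, the real line bundle defined by $\cO(\mathfrak c)$ is trivial along $S\times\{y\}$. After adding $\Gamma\times\{y\}$ to $\mathfrak c$ if necessary, with $y\in S'$, it is also trivial along $\{x\}\times S'$. This does not change $\mathfrak c_{\rm gen}$. Doing this for each $S'$, we may assume that the bundle is trivial on $S\times\Gamma(\R)$.

Choose an affine open subset of $\Gamma\times\Gamma$ containing all real points. By the Stone--Weierstrass theorem, a nowhere vanishing continuous section over $S\times\Gamma(\R)$ can be approximated by an algebraic section on this open set. So $\mathfrak c$ is linearly equivalent to a divisor whose support misses $S\times\Gamma(\R)$.

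On the normalization of each component of this divisor, the pullback of $\alpha$ from the first factor vanishes at all real points. By Witt's theorem it is zero. The value of $(\lambda)\cup\alpha$ at any closed point $x$ has the form $(u)\cup\alpha(x)$. So it vanishes at every point of the generic fiber of the new divisor.
\end{proof}

\subsection{Maps of odd degree to elliptic curves}

\begin{thm}\label{thm:odd}
Let $X$ be a real admissible threefold with nonempty connected real locus. Suppose that there are a morphism $p\colon\Gamma\to E$ of odd degree to a real curve of genus one and a class $\alpha_1\in\Br E$ with $\alpha=p^*\alpha_1$. Then $X$ is stably rational.
\end{thm}

\begin{proof}
We may assume $\alpha\neq0$. By Section~\ref{sec:models}, $S$ is a circle and $S\neq\Gamma(\R)$. So $\alpha_1$ vanishes at a real point, and Lemma~\ref{lem:elliptic} applies to $(E,\alpha_1)$.

Let $\mathfrak c$ be the diagonal minus $\Gamma\times_E\Gamma$. For $y\in\Gamma(\R)$, the fiber of $p$ through $y$ has an odd number of real points, counted with multiplicity. All of them lie in $S$ if $y$ does, and none of them does otherwise. So $\mathfrak c_y$ has even degree on $S$. For a local norm $\lambda\in K(\Gamma)^*$, Lemma~\ref{lem:move} and the projection formula give
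\[(\lambda)\cup\alpha=p^*\bigl((\Nm_p\lambda)\cup\alpha_1\bigr).\]

The function $\Nm_p\lambda$ is a local norm for $\alpha_1$. Indeed, if it has odd order at a point $y$, then $\lambda$ has odd order at some point of odd degree over $y$. So $\alpha_1(y)$ is killed by an extension of odd degree, and is zero. By Lemma~\ref{lem:elliptic} there is $a\in K^*$ with $(a\Nm_p\lambda)\cup\alpha_1=0$. Then $(a\lambda)\cup\alpha=0$. In particular, \eqref{star} holds.

Since $p$ has odd degree, $H^3(K(E),\Z/2)$ injects into $H^3(K(\Gamma),\Z/2)$. So $(\Gamma,\alpha)$ and $(E,\alpha_1)$ have the same groups $G(K)$. The rational norm parametrization of Lemma~\ref{lem:elliptic} is thus also one for $(\Gamma,\alpha)$. We conclude by Theorem~\ref{thm:key} and Lemma~\ref{lem:admissible}.
\end{proof}

\begin{prop}\label{prop:dense}
Let $f_0$ be a separable real binary sextic. Let $S$ be one component of the real locus of the curve $y^2=f_0$, and assume that there is another component. Then there are real sextics $f$ arbitrarily close to $f_0$ with the following property. On $\Gamma\colon y^2=f$, the Brauer class $\alpha$ supported on the component near $S$ is pulled back by a morphism of odd degree to a real elliptic curve.
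\end{prop}

\begin{proof}
Identify the lattices $\Lambda=H_1(\Gamma(\C),\Z)$ for $f$ near $f_0$. They carry the intersection form and the action $\sigma$ of complex conjugation. The eigenspaces $\Lambda^\pm\subset\Lambda_\Q$ of $\sigma$ are Lagrangian and dual to each other.

A basis $x_1,x_2$ of $\Lambda^+$ has a dual basis $y_1,y_2$ of $\Lambda^-$. Let $e$ be the projector onto $\langle x_1,y_1\rangle$ along $\langle x_2,y_2\rangle$. It is self-adjoint and commutes with $\sigma$. The complex structure $I$ on $\Lambda_\R$ anticommutes with $\sigma$, and is determined by the definite symmetric form $\beta(x,x')=x\cdot Ix'$ on $\Lambda^+_\R$. The projector $e$ commutes with $I$ exactly when $\beta(x_1,x_2)=0$.

In genus two the period map is a submersion, and it is compatible with complex conjugation. So $f\mapsto\beta$ is an open map on real sextics.

The circle $S$ lies over an interval between two real branch points. Let $S^*\subset\Gamma(\C)$ be the circle lying over an adjacent such interval. It meets $S$ transversally in one point, and $\sigma[S^*]=-[S^*]$. So $[S]$ and $[S^*]$ span a unimodular $\sigma$-stable sublattice. The orthogonal projector $e_0$ onto it is integral, is of the above form, and fixes $[S]$.

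By weak approximation, choose a rational basis $x_1,x_2$ that is $2$-adically close to a basis defining $e_0$ and, in the real topology, close to a basis that is orthogonal for the form $\beta$ of $f_0$. Then $e$ is integral at $2$ and $e\equiv e_0\pmod2$. By openness, $\beta(x_1,x_2)=0$ for some $f$ close to $f_0$.

For this $f$, the projector $e$ defines a real elliptic curve $E$, the quotient of the Jacobian by the elliptic subcurve with rational homology $\ker e$. Using a real base point we obtain $p\colon\Gamma\to E$. The map $p_*$ is surjective on integral homology, so its adjoint $p^*$ is injective modulo $2$. Also $p^*p_*=(\deg p)\,e$. Since $p^*p_*$ is nonzero modulo $2$ and $e$ is integral at $2$, the degree of $p$ is odd. Moreover $p^*p_*[S]\equiv[S]\pmod2$.

Let $S_1$ be the component of $E(\R)$ containing $p(S)$. Then $p_*[S]$ is a multiple of $[S_1]$, and $[S]\not\equiv0\pmod2$. Hence $p^*[S_1]\equiv[S]\pmod2$. Let $\alpha_1\in\Br E$ be the class supported on $S_1$.

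Let $\gamma$ be a path in $\Gamma(\C)$ between real points $x$ and $y$. The interior crossings of $\gamma$ and $\sigma\gamma$ with $S$ occur in pairs, so $[S]\cdot(\gamma-\sigma\gamma)\equiv\alpha(x)+\alpha(y)$. The same formula holds on $E$. Therefore, modulo $2$,
\[\alpha_1(p(x))+\alpha_1(p(y))\equiv p^*[S_1]\cdot(\gamma-\sigma\gamma)\equiv\alpha(x)+\alpha(y).\]
Taking $y\in S$ shows that $p^*\alpha_1$ and $\alpha$ agree at all real points. So they are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
The members with $\alpha=0$ are rational. Those with $\alpha\neq0$ form an open set, since the sequence of signatures is locally constant. They are admissible by Proposition~\ref{prop:models}. By Theorem~\ref{thm:odd} and Proposition~\ref{prop:dense}, density follows once we know that the sextic depends submersively on the coefficients.

Scaling the equations scales the sextic. So it suffices to show that the first-order variations of its values at its six roots $t_i$ are independent. For a pencil $q_t$, the variation at $t_i$ is a nonzero multiple of $\dot q_{t_i}(w_i)$, where $w_i$ spans the kernel of $q_{t_i}$. These variations are independent because the $w_i$ form a basis of $\C^6$.

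For a double cover, choose $t$ so that $Q_1$ is negative definite. The variation at $t_i$ is a nonzero multiple of $\dot Q_{t_i}(v_i)$, where $v_i$ spans the kernel of $Q_{t_i}$. A relation among these variations gives $\sum c_it_i^jv_iv_i^T=0$ for $j=0,1,2$. Equivalently, $\sum c_iw_iw_i^T=0$ for $w_i=(v_i,t_iv_i)$. These are the kernel vectors of the pencil \eqref{eq:pencil}, so all $c_i$ vanish.

It remains to see that the members with $\alpha\neq0$ are irrational. An intersection of two quadrics in $\PP^5$ is rational if and only if it contains a real line \cite{HT}. If $\alpha\neq0$, its pencil has a member of signature $(5,1)$, so there is no real line. Conversely, if $\alpha=0$ it is rational, so it has one.

For a double cover with $\alpha\neq0$, some $Q_t$ is negative definite and another is positive on a line. Along this line $Q_1Q_3-Q_2^2<0$, so this inequality holds outside the ovals of $\Delta$. Under that hypothesis, \cite[Proposition 3.7]{JJ} shows that $Y$ has an intermediate Jacobian torsor obstruction whenever $\pi_1$ has no section.

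Example~\ref{ex:four} below shows that both open sets are nonempty.
\end{proof}

\subsection{The constant class}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
The threefold $X_f$ is birational to a quadric bundle of genus $g$ with $\Gamma\colon y^2=-f(u)$ and $\cA=\HH\otimes\cO$, where $\HH$ is the algebra of Hamilton quaternions. The set $S=\Gamma(\R)$ is a single circle. Let $\infty\in\Gamma(\R)$ be the point at infinity and put $M=\cO(g\infty)$. We are in case (b) of Proposition~\ref{prop:second}.

Let $\lambda\in K(\Gamma)^*$ be a local norm, and choose $x_0\in\Gamma(\R)$ at which it is a unit. Apply Lemma~\ref{lem:move} to the diagonal minus $\{x_0\}\times\Gamma$. It gives $(\lambda)\cup\alpha=(\lambda(x_0))\cup\alpha$. So $\lambda/\lambda(x_0)$ is a norm, and \eqref{star} holds.

Specializing at a real point shows that $G(K)$ is the group of reduced norms from $\HH\otimes K$. So the multiplicative group of $\HH$, with $c=\Nrd$, is a rational norm parametrization: its fibers over $G(K)$ are smooth quadrics with a rational point. By Theorem~\ref{thm:key} and \eqref{eq:sym}, $\Sym^gX_f$ is stably rational. The statement about double covers follows from Proposition~\ref{prop:models}\eqref{mod:c}.
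\end{proof}

\section{Construction of examples}\label{sec:examples}

We first explain how the examples complete the proof of the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each condition in \eqref{main:equiv} implies that $X(\R)$ is nonempty and connected. So \eqref{main:equiv} follows from Proposition~\ref{prop:models}\eqref{mod:a} and Theorem~\ref{thm:field}. Part \eqref{main:four} is Example~\ref{ex:four}. Part \eqref{main:other} is \cite[Theorem 1.1(6)]{JJ} if $\Dt(\R)\neq\emptyset$, and Proposition~\ref{prop:models}\eqref{mod:b} otherwise.
\end{proof}

Our examples have the diagonal form
\[Q_t=a_1(t)u^2+a_2(t)v^2+a_3(t)w^2.\]
In each of them the $a_i$, viewed as binary quadratic forms, are separable, pairwise coprime and linearly independent. Then $\Delta$ is the preimage under $[u^2:v^2:w^2]$ of a smooth conic transverse to the coordinate triangle, so it is smooth. The curve $\Gamma$ is $y^2=-a_1a_2a_3$.

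\subsection{Stably rational, irrational examples}
Put $s=t^3-3t$, so that $s^2-4=(t^2-4)(t^2-1)^2$. For $c\in\{0,18\}$, the substitution $y'=(t^2-1)y$ gives a map of degree three
\[\Gamma_c\colon y^2=(t^2-4)(t^3-3t-c)\quad\longrightarrow\quad E_c\colon y'^2=(s^2-4)(s-c).\]
Let $S\subset\Gamma_c(\R)$ be the component through infinity. It lies over $t\geq2$ if $c=0$, and over $t\geq3$ if $c=18$. In both cases it is the full preimage in $\Gamma_c(\R)$ of the component of $E_c(\R)$ through infinity. So the class supported on $S$ satisfies the hypothesis of Theorem~\ref{thm:odd}.

\begin{exmp}\label{ex:four}
Consider the following choices, for which $\Gamma=\Gamma_c$. The last column lists the values of $\nu$ on the intervals between real branch points, from $t=-\infty$ to $t=+\infty$.
\[\begin{array}{c|c|c|c|c|c}
 & a_1 & a_2 & a_3 & c & \nu\\ \hline
\text{(i)} & 3-t^2 & -t & 4-t^2 & 0 & 1,2,3,2,1,0\\
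\text{(ii)} & 3-t & 4-t^2 & -(t^2+3t+6) & 18 & 1,2,1,0\\
\text{(iii)} & 2-t & -(t+2)(t+\sqrt3) & -t(t-\sqrt3) & 0 & 1,2,1,2,1,0\\
\text{(iv)} & (t+2)(t-\sqrt3) & t-2 & -t(t+\sqrt3) & 0 & 1,0,1,0,1,2
\end{array}\]
Since $\nu$ takes the value $0$, we have $\Dt(\R)=\emptyset$ in all four cases.

In (i)--(iii) take $X=Y$. It is admissible, its real locus is connected, and $\alpha$ is supported on $S$. So it is stably rational by Theorem~\ref{thm:odd}. It is irrational by the last part of the proof of Theorem~\ref{thm:dense}. We now determine $\Delta(\R)$.

In (i), $\Delta$ is the curve $v^4+4(u^2+w^2)(3u^2+4w^2)=0$, which has no real points.

In (ii) and (iii), consider the triangle of convex combinations of $a_1,a_2,a_3$. The region $Q_1Q_3-Q_2^2\geq0$ is the preimage of the convex set of negative semidefinite combinations. In (ii), this set contains a neighborhood of the vertex $a_3$. It misses the opposite edge, because $a_1$ and $a_2$ are both positive at $t=0$. Its preimage is one disc, so $\Delta(\R)$ is one oval.

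In (iii), the convex set misses the two edges through $a_1$ for the same reason. It meets the third edge, because $a_2+a_3$ is negative definite. Its preimage consists of two discs exchanged by $v\mapsto-v$, so $\Delta(\R)$ is two non-nested ovals.

In (iv), $Y(\R)$ is disconnected and $\pi_1$ has a split fiber. So $\Delta(\R)$ is two nested ovals by \cite[Remark 3]{JJ}. Here we take $X$ to be the other conic bundle with this discriminant cover, namely the blowup of $Z_Q$ from Section~\ref{sec:models}. It has real points, and its class $\alpha$ is supported where $\nu=2$, that is, on $S$. So $X(\R)$ is connected, and $X$ is stably rational by Theorem~\ref{thm:odd}. The pencil has a member of signature $(5,1)$, so $Z_Q$ has no real line and $X$ is irrational \cite{HT}.
\end{exmp}

\subsection{An example of disc type}

\begin{exmp}\label{ex:disc}
Take $a_1=t^2-1$, $a_2=-(t^2+t+1)$ and $a_3=-(t^2-t+1)$. Then $\nu=0$ for $|t|<1$ and $\nu=1$ for $|t|>1$. So $Y$ is of disc type, by the proof of Proposition~\ref{prop:models}. Here $\Gamma$ is $y^2=1-t^6$ and $\alpha=(-1,-1)$. Hence $Y$ is birational to $x^2+y^2+z^2=t^6-1$.

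Setting $z=t^3+r$ gives the Ch\^atelet surface
\[x^2+y^2=-2rt^3-(r^2+1)\]
over $\R(r)$. The cubic in $t$ on the right is irreducible, and its discriminant is $-1$ modulo squares. By \cite[Th\'eor\`eme 1]{BCSS}, a surface $x^2-ay^2=P(t)$, with $P$ an irreducible cubic whose discriminant is the nonsquare $a$, is stably rational over its ground field. Therefore $Y$ is stably rational.
\end{exmp}

\end{document}
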